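\documentclass{article}
\usepackage{latexsym,amssymb,amsmath,amsfonts,theorem}

\title{Stability of Vortex Pairs under Sign-Changing\\
Perturbations by Energy Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark1}[theorem]{Remark}
\newenvironment{remark}{\begin{remark1}\rm}{\end{remark1}}
\newtheorem{definition1}[theorem]{Definition}
\newenvironment{definition}{\begin{definition1}\rm}{\end{definition1}}
\newtheorem{example1}[theorem]{Example}
\newenvironment{example}{\begin{example1}\rm}{\end{example1}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bo}{\bar\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ink}{\rule{.3\baselineskip}{.35\baselineskip}}
\newcommand{\bpr}{\begin{trivlist}\item[]{\bf Proof. }}
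\newcommand{\bprof}[1]{\begin{trivlist}\item[]{\bf Proof of #1. }}
\newcommand{\epr}{~~\nolinebreak\hspace*{\fill}$\ink$\end{trivlist}}

\begin{document}\maketitle

\begin{abstract}
\noindent
We prove that Lamb's dipole, and more generally every compact, isolated set
of vortex pairs that locally maximise the energy in Kelvin's sense, is
orbitally Lyapunov stable for the Euler equations in a half plane. Earlier
nonlinear stability theorems require the perturbed vorticity to be
non-negative and its impulse to be close to that of the pair. We remove both
conditions: the perturbation may have either sign, and has only to be bounded
and small in $L^1$. Following Patrick, Roberts and Wulff, we test the energy
on the set of states which cannot be separated from the pair in the
non-Hausdorff space of rearrangement classes. The test does not apply
directly, because weak eddies can carry energy and impulse to infinity. We
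overcome this with a localised energy-momentum function which is almost
monotone, uniformly in time.
\end{abstract}

\footnotesize
\tableofcontents
\normalsize

\section{Introduction}

According to a principle which goes back to Kelvin \cite{Kelvin}, a vortex
that travels steadily through an ideal fluid is a critical point of the
kinetic energy among the flows which have the same impulse and whose vorticity
is a rearrangement of its own. It ought to be stable if the critical point is
a maximum. Arnold \cite{Arnold} developed such ideas into stability theorems
for plane flows, Benjamin \cite{Benjamin} proposed using them for travelling
vortices, and Burton \cite{B05} proved the stability of isolated maxima in
bounded planar domains. In this paper we prove the principle for vortex pairs,
with no restriction on the sign of the perturbed vorticity.

A \emph{vortex pair} is a travelling wave of the planar Euler equations whose
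vorticity is odd under reflection in the line of travel and non-negative on
one side of it. Flows with this mirror symmetry are the same as flows in a
half plane bounded by a wall, and we work in that setting throughout. The best
known example is the circular dipole of Chaplygin and Lamb \cite{Lamb}.
Orbital stability of sets of energy maximising pairs was established by
Burton, Nussenzveig Lopes and Lopes Filho \cite{BNL} and by Burton \cite{B21}.
Lamb's dipole was treated by Abe and Choi \cite{AC} and Abe, Choi and Jeong
\cite{ACJ}, and trains of dipoles by Abe, Jeong and Yao \cite{AJY}.

All the nonlinear results known to us assume that the perturbed vorticity is
non-negative in the whole half plane, and that its impulse is close to that of
the wave. Without the sign condition we know only of the spectral stability
theorem of Li, Song and Zhou \cite{LSZ} for Lamb's dipole. The non-negative
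vorticities do not form a neighbourhood of the wave, and the nonlinear
theorems say nothing about the effect of even one weak eddy of the opposite
sign. Is any vortex pair stable under \emph{all} small perturbations in the
half plane?

We show that the answer is yes, and that Kelvin's criterion suffices
(Theorem~\ref{main}). The initial vorticity has to satisfy a fixed $L^\infty$
bound and be close to the wave in $L^1$. Nothing is assumed about its sign,
its impulse or the size of its support. The theorem applies to Lamb's dipole
(Corollary~\ref{lamb}) and to Burton's pairs of prescribed impulse
(Corollary~\ref{burton}). It also covers maxima which are only local.

Our approach comes from the work of Patrick, Roberts and Wulff \cite{PRW} on
finite dimensional Poisson systems. They observed that if the space of
symplectic leaves is not Hausdorff then the energy must be tested on the
\emph{$T_2$-set} of an equilibrium, the union of the leaves which cannot be
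separated from its own. The equilibrium is stable if the energy isolates it
there. Their proof, which extends one of Montaldi \cite{Montaldi}, takes a
limit of the points at which unconfined trajectories leave a neighbourhood. We
use the same test and the same limit. The leaves are now rearrangement
classes, compactness is provided by the weak topology, and the $T_2$-set is a
convex set familiar from \cite{B05,Douglas}.

What fails is the continuity of the energy and the impulse. Two vanishingly
weak eddies of opposite signs can absorb finite amounts of both, and so the
conserved quantities do not confine the flow (Example~\ref{wild}). Our main
estimate, Proposition~\ref{mono}, shows that the dynamics cannot exploit this.
The pair outruns whatever it sheds, so each fluid particle passes it at most
once. The effect of the perturbation is therefore bounded by a multiple of its
total mass, however long the flow runs. Vorticity shed by the pair itself
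need not be as small, but it contributes with a favourable sign.

Several devices in the proof have earlier sources. Transporting the
unperturbed vorticity with the perturbed flow is taken from \cite{B05}. Almost
monotone localisations of conserved quantities were introduced for dispersive
equations by Martel and Merle \cite{MM}. For non-negative perturbations of
Lamb's dipole, Choi and Jeong \cite{CJ} estimated the speed of the dipole and
showed that it leaves fluid behind, and exchanges of energy and impulse are
estimated along particle paths in \cite{AJY}.

The paper is arranged as follows. Section~\ref{topology} introduces the
$T_2$-sets and explains why conservation laws are not enough.
Section~\ref{test} states the stability theorem and deduces it from the main
estimate, and Section~\ref{examples} applies it. The estimate is proved in
Section~\ref{beyond}.

\section{Topology and Stability}\label{topology}

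In this section we fix notation and describe the states which cannot be
separated from a given non-negative vorticity.

\subsection{Flows in a Half Plane}

Let $\Pi=\{x\in\R^2:x_2>0\}$ and $B_r=\{x\in\Pi:|x|\le r\}$. Write
$\bar y=(y_1,-y_2)$ and $\tau_sf(x)=f(x_1-s,x_2)$. By a \emph{translate} we
always mean a horizontal one. The Euler equations are
\[
\partial_t\omega+u\cdot\nabla\omega=0,\qquad
u=u[\omega]=(\partial_2\psi,-\partial_1\psi),\qquad
\psi=\psi[\omega]=\int_\Pi G(\cdot,y)\omega(y)\,dy,
\]
where $G(x,y)=\frac1{2\pi}\log\bigl(|x-\bar y|/|x-y|\bigr)$.

A bounded initial vorticity with bounded support determines a unique global
solution \cite{Yudovich,MP}, and these are the solutions we consider. The
velocity is bounded and continuous, and $t\mapsto\omega(t)$ is continuous in
$L^1$. The vorticity is transported by a flow of area preserving
homeomorphisms of $\Pi$. Thus $\omega(t)$ is a \emph{rearrangement} of
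$\omega(0)$: the two functions have the same distribution of non-zero values.
The energy and the impulse,
\[
E(\omega)=\frac12\iint G(x,y)\omega(x)\omega(y)\,dx\,dy,\qquad
P(\omega)=\int x_2\,\omega\,dx,
\]
are conserved.

We have $|x-\bar y|\le|x-y|+2\min(x_2,y_2)$ and
$|x-\bar y|\ge\max(|x-y|,x_2,y_2)$. Direct calculation gives
\[
|\nabla_xG|=\frac{y_2}{\pi|x-y||x-\bar y|},\qquad
\partial_{x_1}G=-\frac{2(x_1-y_1)x_2y_2}{\pi|x-y|^2|x-\bar y|^2}.
\]
So $\partial_{x_1}G$ is antisymmetric in $x$ and $y$, and
\begin{equation}\label{kernels}
0\le G\le\frac{\min(x_2,y_2)}{|x-y|},\qquad
|\nabla_xG|\le\frac{y_2}{|x-y||x-\bar y|},\qquad
|\partial_{x_1}G|\le\frac{\min(x_2,y_2)}{|x-y||x-\bar y|}.
\end{equation}
If $If(x)=\int|f(y)|\,|x-y|^{-1}dy$ then it follows that
\begin{equation}\label{potential}
|u[f]|\le If,\qquad|\psi[f]|\le x_2\,If,\qquad
If\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}.
\end{equation}

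Lifting a non-negative vorticity away from the wall increases its energy. For
$h\ge0$ put $\xi^h(x)=\xi(x_1,x_2-h)$, with $\xi^h=0$ for $x_2\le h$. Then
\[
E(\xi^h)-E(\xi)=\frac1{2\pi}\int_0^h\!\!\iint
\frac{x_2+y_2+2s}{|x-\bar y+2se_2|^2}\,\xi(x)\xi(y)\,dx\,dy\,ds .
\]
Restricting the inner integral to $B_r\times B_r$ gives, for $\xi\ge0$ and
$0\le h\le r$,
\begin{equation}\label{lift}
E(\xi^h)-E(\xi)\ge\frac h{16\pi r^2}\int_{B_r}\xi\int_{B_r}x_2\,\xi .
\end{equation}

\subsection[$T_2$-Sets]{$\mathbf{T_2}$-Sets}

Fix a bounded function $\bo\ge0$ with bounded support and with
$\Gamma=\int\bo>0$.

\begin{definition}
The \emph{$T_2$-set} of $\bo$ is
\[
T_2(\bo)=\Bigl\{\xi\in L^1(\Pi):\ \xi\ge0,\ \
\int(\xi-s)_+\le\int(\bo-s)_+\ \mbox{ for all }s\ge0\Bigr\}.
\]
\end{definition}

To explain the name, let $\omega_n$ be uniformly bounded and converge to $\bo$
in $L^1$, and let $\tilde\omega_n$ be a rearrangement of $\omega_n$. By
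convexity every weak $L^2$ limit of the $\tilde\omega_n$ lies in $T_2(\bo)$.
Conversely, Douglas \cite{Douglas} showed that every element of $T_2(\bo)$ is
a weak limit of rearrangements of $\bo$. So this is the analogue of the set in
\cite{PRW}, with initial states converging strongly and later states weakly.
Only the definition is used below.

The elements of $T_2(\bo)$ satisfy $\|\xi\|_p\le\|\bo\|_p$ for
$p=1,2,\infty$. The set is preserved by translations, by lifting, and by
multiplication by functions with values in $[0,1]$. The next lemma takes the
place of local compactness.

\begin{lemma}\label{compact}
Let $\zeta_n$ be rearrangements of $\bo$ and let $B=B_\varrho$. Along a
subsequence, $\xi_n=\zeta_n\one_B$ converges weakly in $L^2$ to some
$\xi\in T_2(\bo)$, with $E(\xi_n)\to E(\xi)$ and $P(\xi_n)\to P(\xi)$. If
$\xi$ is a rearrangement of $\bo$ then $\zeta_n\to\xi$ in $L^1(\Pi)$ along
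this subsequence.
\end{lemma}

\bpr
The inequalities defining $T_2(\bo)$ pass to weak limits by convexity. The
energy converges because $G\in L^2(B\times B)$, and the impulse because $x_2$
is bounded on $B$. If $\xi$ is a rearrangement of $\bo$ then
$\|\xi_n\|_2\le\|\xi\|_2$, so $\xi_n\to\xi$ strongly in $L^2(B)$ and hence in
$L^1(B)$. Finally $\|\zeta_n-\xi_n\|_1=\Gamma-\int\xi_n\to0$.
\epr

The energy and impulse of the part of $\zeta_n$ outside $B$ are lost in this
limit. The following example shows that, once both signs are allowed, the
conservation laws give no useful control of the loss.

\begin{example}\label{wild}
Let $\xi$ be any rearrangement of $\bo$ with bounded support and
$E(\xi)<E(\bo)$. Let $\beta_p$ be the characteristic function of the disc of
small area $\gamma$ centred at $p$. Fix distinct points $p,q\in\Pi$ at the
same height and outside the support of $\bo$, and put
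\[
\omega_\gamma=\bo+\beta_p-\beta_q,\qquad
\xi_\gamma=\xi+\beta_{p'}-\beta_{q'},
\]
where $q'=(0,H)$ and $p'=\bigl(\ell,H+(P(\bo)-P(\xi))/\gamma\bigr)$ with
$\ell\ge1$. For large $H$ the function $\xi_\gamma$ is a rearrangement of
$\omega_\gamma$ with the same impulse. As $H\to\infty$, uniformly for bounded
$\ell$,
\[
E(\xi_\gamma)\longrightarrow E(\xi)+\frac{\gamma^2}{2\pi}\log|p'-q'|
+O(\gamma^2|\log\gamma|).
\]
For small $\gamma$ this limit is less than $E(\omega_\gamma)$ when $\ell=1$
and greater when $\ell$ is large. So $H$ and $\ell$ can be chosen to make the
two energies equal. Then $\omega_\gamma$ and $\xi_\gamma$ have the same energy,
impulse and Casimirs, although they converge in $L^1$ to $\bo$ and $\xi$
respectively. No function of these invariants can keep a solution near $\bo$
away from $\xi$.
\end{example}

\section{Stability of Vortex Pairs}\label{stability}

In this section we show that, in spite of Example~\ref{wild}, a pair is stable
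if the energy and impulse isolate it in its $T_2$-set.

\subsection{A Topological Test}\label{test}

Maximisers are not always known to be unique, so we formulate the test for
sets. Given a set $\Sigma$ of vorticities, write
$d(\omega)=\inf_{\sigma\in\Sigma}\|\omega-\sigma\|_1$.

\begin{definition}\label{kelvin}
We call $\Sigma$ a \emph{Kelvin set} if it consists of all the translates of
the elements of a non-empty set $\Sigma_0$, and the following conditions hold.
\begin{enumerate}
\item
The set $\Sigma_0$ is compact in $L^1$. Its elements are rearrangements of
$\bo$, vanish outside a fixed half disc $B_r$, satisfy $\int x_1\sigma=0$, and
have the same energy $E_0$ and impulse $P_0$.
\item
There exists $\epsilon_*>0$ such that, if $\xi\in T_2(\bo)$ has bounded support
and
\[
d(\xi)\le\epsilon_*,\qquad P(\xi)=P_0,\qquad E(\xi)\ge E_0,
\]
then $\xi\in\Sigma$.
\end{enumerate}
\end{definition}

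When $\Sigma_0$ is a single point, the second condition says that it is a
strict local maximiser of the energy at fixed impulse, up to translation. Note
that this condition involves only non-negative vorticities. The infimum
defining $d(\omega)$ is attained whenever $d(\omega)<\Gamma$, since distant
translates are then excluded.

\begin{theorem}\label{main}
Let $\Sigma$ be a Kelvin set. For all $M,\epsilon>0$ there exists $\delta>0$
such that every solution with $\|\omega(0)\|_\infty\le M$ and
$d(\omega(0))\le\delta$ satisfies
\[
d(\omega(t))\le\epsilon\qquad\mbox{for all }t\in\R.
\]
\end{theorem}

By interpolation and (\ref{potential}), the vorticity also stays close to
$\Sigma$ in every $L^p$ with $p<\infty$, and the velocity stays uniformly
close to that of an element of $\Sigma$.

The proof rests on two results about the energy-momentum functions $E-WP$.
Define
\[
c=\frac{P_0}{64\pi r^2},\qquad W_-=\frac c2,\qquad W_+=\frac{4E_0}{P_0}.
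\]
The first result is dynamical, and is proved in Section~\ref{beyond}. Its
constants do not depend on $T$.

\begin{proposition}\label{mono}
Given $M$ there exist positive constants $\epsilon_0,\delta_0,r_1,C$ with the
following property. Suppose that a solution satisfies
\[
\|\omega(0)\|_\infty\le M,\qquad d(\omega(0))\le\delta,\qquad
d(\omega(t))\le\epsilon_0\ \mbox{ for }0\le t\le T,
\]
where $0<\delta\le\delta_0$. Then, after a translation, $\omega(T)$ has a
nearest element of $\Sigma$ which vanishes outside $B_{r_1}$, and there is a
rearrangement $\zeta$ of $\bo$ such that $\|\omega(T)-\zeta\|_1\le\delta$ and
\[
(E-WP)(\zeta\one_{B_{r_1}})\ge E_0-WP_0-C\delta^{1/3}
\qquad\mbox{for }W=W_\pm.
\]
\end{proposition}

The second result shows that these two inequalities can replace the
conservation of energy and impulse.

\begin{lemma}\label{two}
For each $\varrho>0$ there exists $\epsilon_1>0$ such that, if
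$\xi\in T_2(\bo)$ vanishes outside $B_\varrho$ and satisfies
$d(\xi)\le\epsilon_1$ and
\begin{equation}\label{both}
E(\xi)-E_0\ge W\bigl(P(\xi)-P_0\bigr)\qquad\mbox{for }W=W_\pm,
\end{equation}
then $\xi\in\Sigma$.
\end{lemma}

\bpr
Translate $\xi$ so that it has a nearest element $\sigma$ in $\Sigma_0$, and
write $P=P(\xi)$. Then $|P-P_0|\le\max(\varrho,r)\epsilon_1$. We take
$\epsilon_1$ small and exclude the cases $P>P_0$ and $P<P_0$.

If $P>P_0$ then $(P_0/P)\xi$ lies in $T_2(\bo)$, has impulse $P_0$ and is
within $\epsilon_*$ of $\sigma$. By Definition~\ref{kelvin} its energy is at
most $E_0$. As $P\le2P_0$, we obtain
\[
E(\xi)-E_0\le E_0\frac{P^2-P_0^2}{P_0^2}\le\frac{3E_0}{P_0}(P-P_0),
\]
which contradicts (\ref{both}) for $W_+$.

If $P<P_0$ put $h=(P_0-P)/\int\xi$, so that $P(\xi^h)=P_0$. The number $h$ is
small, and $\|\sigma^h-\sigma\|_1\to0$ as $h\to0$ uniformly on the compact set
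$\Sigma_0$. Hence $d(\xi^h)\le\epsilon_*$ and $E(\xi^h)\le E_0$. We also have
$\int_{B_r}\xi\ge\Gamma/2$ and $\int_{B_r}x_2\xi\ge P_0/2$. So (\ref{lift})
and $\int\xi\le\Gamma$ give
\[
E_0\ge E(\xi)+c\Gamma h\ge E(\xi)+c(P_0-P),
\]
which contradicts (\ref{both}) for $W_-$.

Therefore $P=P_0$ and $E(\xi)\ge E_0$, and so $\xi\in\Sigma$.
\epr

\bprof{Theorem \ref{main}}
The reflection $(t,x_1)\mapsto(-t,-x_1)$ takes solutions to solutions and
Kelvin sets to Kelvin sets, so it is enough to consider $t\ge0$. Let
$\epsilon_1$ be given by Lemma~\ref{two} with $\varrho=r_1$. We may assume that
$\epsilon\le\min(\epsilon_0,\epsilon_1)$.

Suppose that no $\delta$ works. Then there are solutions $\omega_n$, bounded by
$M$, with $d(\omega_n(0))\le\delta_n\to0$, and first times $T_n>0$ at which
$d(\omega_n(T_n))=\epsilon$. Translate $\omega_n(T_n)$ as in
Proposition~\ref{mono}, and let $\sigma_n\in\Sigma$ and $\zeta_n$ be the nearest
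element and the rearrangement which it provides. Put
$\xi_n=\zeta_n\one_{B_{r_1}}$, so that
$\|\xi_n-\sigma_n\|_1\le\epsilon+\delta_n$.

Along a subsequence the $\sigma_n$ converge in $L^1$ to an element of
$\Sigma$ and, by Lemma~\ref{compact}, the $\xi_n$ converge weakly to some
$\xi\in T_2(\bo)$. Weak lower semicontinuity of the norm gives
$d(\xi)\le\epsilon$, and Proposition~\ref{mono} gives (\ref{both}). Hence
$\xi\in\Sigma$ by Lemma~\ref{two}. In particular $\xi$ is a rearrangement of
$\bo$, and so $\zeta_n\to\xi$ in $L^1$. It follows that
$d(\omega_n(T_n))\to0$, which is a contradiction.
\epr

\subsection{Examples}\label{examples}

Let $c_0$ be the first positive zero of the Bessel function $J_1$. Lamb's dipole
of unit radius and unit speed is the solution $\tau_t\omega_L$, where
\[
\omega_L(x)=-\frac{2c_0}{J_0(c_0)}\,J_1(c_0|x|)\,\frac{x_2}{|x|}\,\one_{B_1}(x).
\]
It has impulse $\pi$. Other radii and speeds are obtained by scaling. We use the
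following theorem of Abe and Choi \cite{AC}, which builds on Burton's
uniqueness theorem \cite{B96}: for all sufficiently large $\nu$, the maximisers
of
\[
E(\xi)-\frac1{2c_0^2}\|\xi\|_2^2\quad\mbox{on}\quad
\bigl\{\xi\in L^2(\Pi):\ \xi\ge0,\ P(\xi)=\pi,\ \|\xi\|_1\le\nu\bigr\}
\]
are exactly the translates of $\omega_L$.

\begin{corollary}\label{lamb}
For all $M,\epsilon>0$ there exists $\delta>0$ such that, for every solution
with $\|\omega(0)\|_\infty\le M$ and $\|\omega(0)-\omega_L\|_1\le\delta$,
there is a $C^1$ function $z$ satisfying
\[
\|\omega(t)-\tau_{z(t)}\omega_L\|_1\le\epsilon,\qquad|\dot z(t)-1|\le\epsilon
\qquad\mbox{for all }t\in\R.
\]
\end{corollary}

\bpr
Take $\bo=\omega_L$ and $\Sigma_0=\{\omega_L\}$. Every $\xi\in T_2(\omega_L)$
has $\|\xi\|_1\le\|\omega_L\|_1$ and $\|\xi\|_2\le\|\omega_L\|_2$. If also
$P(\xi)=\pi$ and $E(\xi)\ge E(\omega_L)$ then $\xi$ is a maximiser in the
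theorem just quoted, and so a translate of $\omega_L$. Thus the translates form
a Kelvin set and Theorem~\ref{main} applies. The function $z$ is provided by
Lemma~\ref{frame} below, in which $V(\omega_L)=1$.
\epr

Next we consider an arbitrary vorticity distribution.

\begin{corollary}\label{burton}
Let $P_0>0$ and let $\Sigma$ be the set of maximisers of $E$ on
$\{\xi\in T_2(\bo):P(\xi)=P_0\}$. Suppose that $\Sigma$ consists of
rearrangements of $\bo$, and is the set of translates of a non-empty
$L^1$-compact set. Then $\Sigma$ is a Kelvin set, and so is stable in the sense
of Theorem~\ref{main}.
\end{corollary}

This is the variational problem of Burton \cite{B21}. He derives the
compactness from the assumption that all maximisers are rearrangements, which
holds when $P_0$ is large, and proves stability under non-negative
perturbations.

\bpr
Let $\Sigma_1$ be the compact set. It is enough to show that its elements vanish
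outside a common half disc, since centring them then gives $\Sigma_0$.

By compactness and (\ref{lift}) there exist $r',c'>0$ such that
$E(\xi^h)\ge E(\xi)+c'\Gamma h$ whenever $0\le h\le r'$ and $\xi\ge0$ agrees on
$B_{r'}$ with an element of $\Sigma_1$. By compactness and (\ref{potential})
there exists $r''\ge r'$ such that $I\sigma\le c'/2$ outside $B_{r''}$ for all
$\sigma\in\Sigma_1$.

If some $\sigma\in\Sigma_1$ does not vanish outside $B_{r''}$, choose a set $S$
there for which $p=\int_Sx_2\sigma$ is small and positive. Put
$\xi=\sigma-\sigma\one_S$ and $h=p/\int\xi\ge p/\Gamma$. Then
$E(\xi)\ge E(\sigma)-\int_S\psi[\sigma]\sigma\ge E(\sigma)-c'p/2$. So
$\xi^h\in T_2(\bo)$ has impulse $P_0$ and energy at least $E(\sigma)+c'p/2$,
which is impossible.
\epr

\section{Beyond Conserved Quantities}\label{beyond}

In this section we prove Proposition~\ref{mono}. We first pass to a frame which
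moves with the pair, then describe the particle paths in that frame, and
finally differentiate a localised energy-momentum function along them.

We may assume that $M\ge\|\bo\|_\infty$. Fix $\eta>0$ so small that
\begin{equation}\label{eta}
\eta\le\min(1,c),\qquad5\eta\le W,\qquad(c+9+W)\eta\le cW
\qquad\mbox{for }W=W_\pm.
\end{equation}
Let $\omega$ be a solution as in the proposition, with $\epsilon_0$ still to be
chosen and $\delta_0\le\epsilon_0$. Constants denoted by $C$, or implicit in
$O(\cdot)$, depend only on $\Sigma$ and $M$.

\subsection{The Moving Frame}

For $\sigma\in\Sigma_0$, the speed of the centre of vorticity is
\[
V(\sigma)=\frac1\Gamma\int\sigma\,u_1[\sigma]
=\frac1{2\pi\Gamma}\iint\frac{x_2+y_2}{|x-\bar y|^2}\,\sigma(x)\sigma(y)\,dx\,dy
\ \ge\ \frac{P_0}{4\pi r^2}=16c.
\]
The other term of $\partial_{x_2}G$ is antisymmetric and does not contribute.

\begin{lemma}\label{frame}
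If $\epsilon_0$ is small enough there is a function $z\in C^1[0,T]$ with the
following property. If $\sigma\in\Sigma_0$ and $\tau_s\sigma$ is a nearest
element to $\omega(t)$, then
\[
z(t)-s=O\bigl(d(\omega(t))\bigr),\qquad
\dot z(t)-V(\sigma)=O\bigl(d(\omega(t))^{1/2}\bigr).
\]
In particular $|z(t)-s|\le r$ and $3c\le\dot z\le C$.
\end{lemma}

\bpr
Let $f$ be a smooth compactly supported function on $\R$ with $f(a)=a$ for
$|a|\le2r$, and put $F(t,z)=\int f(x_1-z)\omega(t,x)\,dx$. This is a $C^1$
function, with $\partial_tF=\int f'(x_1-z)u_1\omega$.

Suppose that $\|\omega(t)-\tau_s\sigma\|_1\le e\le2\epsilon_0$. For
$|z-s|\le r$ we have, using (\ref{potential}),
\[
F=\Gamma(s-z)+O(e),\qquad\partial_zF=-\Gamma+O(e),\qquad
\partial_tF=\Gamma V(\sigma)+O(e^{1/2}).
\]
So $F(t,\cdot)$ has a unique zero $z(t)$ in $[s-r,s+r]$, and $z(t)-s=O(e)$.

This zero does not depend on the choice of $(s,\sigma)$. Indeed, if
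$(s',\sigma')$ is another choice then
$\|\tau_s\sigma-\tau_{s'}\sigma'\|_1\le4\epsilon_0$. The two supports must meet,
so $|s-s'|\le2r$, and comparing first moments about $s$ gives
$\Gamma|s-s'|\le12r\epsilon_0$. For small $\epsilon_0$ both zeros therefore lie
in both intervals.

Since $\omega$ is continuous in $L^1$, one choice serves for all nearby times.
The implicit function theorem now shows that $z$ is $C^1$, with
$\dot z=-\partial_tF/\partial_zF$.
\epr

From now on all positions are measured from the point $(z(t),0)$. A particle
path $X(t)$ then satisfies $\dot X=u-\dot ze_1$, and $|\dot X|\le C$.

Choose $\sigma_0\in\Sigma$ nearest to $\omega(0)$. Let $\zeta(t)$ and $\phi(t)$
be the functions obtained by transporting $\sigma_0$ and $\omega(0)-\sigma_0$
with the flow of $\omega$, and put $\mu=\zeta+|\phi|$. Then $\zeta(t)$ is a
rearrangement of $\bo$, $\zeta(0)$ vanishes outside $B_{2r}$, and
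\[
\omega=\zeta+\phi,\qquad\|\phi(t)\|_1\le\delta,\qquad
|\omega|\le\mu\le3M,\qquad\|\mu(t)\|_1\le C.
\]
At each time $\mu$ is within $3\epsilon_0$ in $L^1$ of an element of $\Sigma$
which vanishes outside $B_{2r}$. So for $|x|>2r$ we have
$I\mu(x)\le\Gamma/(|x|-2r)+C\epsilon_0^{1/2}$. We can therefore fix $r_0>2r$
and $\epsilon_0$ so that
\begin{equation}\label{far}
I\mu(t,x)\le\eta\qquad\mbox{for }|x|\ge r_0,\ 0\le t\le T.
\end{equation}
Put $r_1=16r_0$, $B=B_{r_1}$ and $\Omega=\Pi\setminus B$.

\subsection{Particle Paths}

The next lemma says that particles pass the pair only once, and that those
which escape from it keep receding.

\begin{lemma}\label{paths}
Let $X:[0,T]\to\Pi$ be a particle path.
\begin{enumerate}
\item
If $g\ge0$ is non-increasing on $[0,\infty)$ then
\[
\int_{\{t:\,X(t)\in\Omega\}}g(|X(t)|)\,dt\le\frac2c\int_0^\infty g(s)\,ds .
\]
\item
If $|X(0)|\le r_0$ then $\frac d{dt}|X|\ge c$ whenever $X(t)\in\Omega$.
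\end{enumerate}
\end{lemma}

\bpr
Outside $B_{r_0}$ we have $|u|\le c$ by (\ref{potential}), (\ref{eta}) and
(\ref{far}). Since $\dot z\ge3c$, it follows that $\dot X_1\le-2c$ there, and
that $\dot X$ lies in the convex cone $K=\{v:|v_2|\le-v_1/2\}$.

Consider a component of $\{t\in[0,T]:|X(t)|>r_0\}$ which contains neither $0$
nor $T$. It begins and ends with $|X|=r_0$, so on it $|X_1|\le r_0$ and
$X_2\le2r_0$. The path can therefore meet $\Omega$ only during the components
which contain $0$ or $T$, and there are at most two of these.

\smallskip\noindent{\em 1.}\quad
On each such component $\dot X_1\le-2c$, and so
\[
\int g(|X|)\,dt\le\int g(|X_1|)\,dt\le\frac1c\int_0^\infty g .
\]

\smallskip\noindent{\em 2.}\quad
The component containing $t$ begins at a time $t_0$ with $|X(t_0)|=r_0$. Both
$X(t)-X(t_0)$ and $\dot X(t)$ lie in $K$, and the cosine of the angle between
two vectors of $K$ is at least $3/5$. Hence, for $|X|\ge16r_0$,
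\[
X\cdot\dot X\ge\Bigl(\tfrac35(|X|-r_0)-r_0\Bigr)|\dot X|
\ge\tfrac12|X||\dot X|\ge c|X| .
\]
\epr

Since the flow preserves area, the first part implies that
\begin{equation}\label{once}
\int_0^T\!\!\int_\Omega g(|x|)\,|f(t,x)|\,dx\,dt
\le\frac2c\,\|f(0)\|_1\int_0^\infty g
\end{equation}
for every function $f$ which is transported by the flow.

\subsection{A Localised Energy-Momentum Function}

Let $R\ge2r_1$ be a large parameter, on which the constants $C$ do not depend.
Define
\[
k(s)=\frac{R^2}{\bigl(R+(s-r_1)_+\bigr)^2},\qquad
\kappa(s)=-k'(s)=\frac{2R^2}{(R+s-r_1)^3}\quad(s>r_1),
\]
and put $\chi(x)=k(|x|)$ and $\theta=1-\chi$. Thus $\theta$ vanishes on $B$ and
$\kappa$ is decreasing. We will use the elementary bounds
\begin{equation}\label{weight}
\int_0^\infty k\le2R,\qquad sk(s)\le R,\qquad s\kappa(s)\le2k(s),\qquad
\theta(x)\le\frac{2(|x|-r_1)_+}R .
\end{equation}
For $W=W_\pm$ define the localised function and the flux
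\[
\mathcal H(f)=E(f)-E(\theta f)-WP(\chi f),\qquad
J(f)=\int_\Omega x_2\,\kappa(|x|)\,|f|\,dx .
\]
Note that $J(\mu)=J(\zeta)+J(\phi)$.

\begin{lemma}\label{identity}
The function $t\mapsto\mathcal H(\omega(t))$ is absolutely continuous and, for
almost every $t$,
\begin{equation}\label{derivative}
\frac d{dt}\mathcal H(\omega)
=\int_\Omega\bigl(Wx_2-\psi[\theta\omega]\bigr)\,\omega\,\dot\theta\,dx-A-WD .
\end{equation}
Here $\dot\theta=\kappa(|X|)\frac d{dt}|X|$ is the derivative of $\theta$ along
particle paths, and
\begin{align*}
A&=\iint\theta(x)\bigl(\chi(x)-\chi(y)\bigr)\,u(x)\cdot\nabla_xG(x,y)\,
\omega(x)\omega(y)\,dx\,dy,\\
D&=-\frac12\iint\bigl(\chi(x)-\chi(y)\bigr)\,\partial_{x_1}G(x,y)\,
\omega(x)\omega(y)\,dx\,dy .
\end{align*}
\end{lemma}

\bpr
Write $E(\theta\omega)$ as an integral over pairs of particles $X,Y$. Distinct
particles never meet, so the factor $G(X,Y)\theta(X)\theta(Y)$ is Lipschitz on
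$[0,T]$. Its derivative is integrable over time and over pairs of particles, by
(\ref{kernels}), the boundedness of the support and the preservation of area.
We may therefore differentiate under the integral. The velocity of the frame
drops out because $G$ is translation invariant, and $\dot\theta=0$ almost
everywhere on $B$. This gives
\[
\frac d{dt}E(\theta\omega)=\int_\Omega\psi[\theta\omega]\,\omega\,\dot\theta
+\int\theta\omega\,u\cdot\nabla\psi[\theta\omega].
\]
Since $u\cdot\nabla\psi[\omega]=0$, we can replace $\nabla\psi[\theta\omega]$ by
$\nabla\psi[\theta\omega]-\theta\nabla\psi[\omega]$ in the last integral, which
then becomes $A$. Similarly
\[
\frac d{dt}P(\chi\omega)=-\int_\Omega x_2\,\omega\,\dot\theta+\int\chi\omega u_2,
\]
and the last integral equals $D$ by the antisymmetry of $\partial_{x_1}G$.
Finally $E(\omega)$ is constant.
\epr

The terms $A$ and $D$ have no sign. The next lemma bounds them by a small
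multiple of the flux and an error which (\ref{once}) makes small after
integration in time. Put
\[
g(s)=\frac1{(1+s)(R+s)}+R^{-3/2}k(s).
\]
This function is non-increasing, and $\int_0^\infty g\le CR^{-1/2}$.

\begin{lemma}\label{commutators}
If $R$ is large enough, depending only on $\Sigma$ and $M$, then
\[
|A|\le9\eta J(\mu)+C\int_\Omega g(|x|)\mu\,dx,\qquad
|D|\le\eta J(\mu)+C\int_\Omega g(|x|)\mu\,dx .
\]
\end{lemma}

\bpr
Let
\[
q(x,y)=\frac{|\chi(x)-\chi(y)|}{|x-y|\,|x-\bar y|}.
\]
This function is symmetric and vanishes on $B\times B$. By (\ref{kernels}), and
since $|u|\le\eta$ on $\Omega$,
\[
|A|\le\eta\iint_{x\in\Omega}y_2\,q\,\mu(x)\mu(y),\qquad
|D|\le\frac12\iint\min(x_2,y_2)\,q\,\mu(x)\mu(y).
\]
We divide the pairs $(x,y)$ into three classes.

\smallskip\noindent{\em 1. One point in $B$.}\quad
Let $x\in\Omega$ and $y\in B$, so that $|\chi(x)-\chi(y)|=\theta(x)$ and
$|x-y|\ge|x|-r_1$. If $|x|\le2r_1$ then $y_2q\le\theta(x)/|x-y|\le2/R$ by
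(\ref{weight}). If $|x|>2r_1$ then
\[
y_2q\le\frac{4r_1}{|x|^2}\min\Bigl(1,\frac{2|x|}R\Bigr).
\]
In both cases $y_2q\le Cg(|x|)$. So the pairs with one point in $B$ contribute
at most $C\int_\Omega g\mu$ to each of $|A|$ and $|D|$.

\smallskip\noindent{\em 2. Both points in $\Omega$.}\quad
Since $\kappa$ is decreasing,
\begin{equation}\label{outer}
q(x,y)\le\frac{\kappa(\min(|x|,|y|))}{|x-y|}.
\end{equation}
By symmetry and (\ref{far}), all these pairs together contribute to $|D|$ at
most
\[
\int_\Omega x_2\,\kappa(|x|)\,\mu(x)\,I\mu(x)\,dx\le\eta J(\mu).
\]
This proves the bound on $D$.

For $A$, suppose first that $|y|\le\max(2|x|,R)$. Then
$R+|y|-r_1\le2(R+|x|-r_1)$, so the numerator in (\ref{outer}) is at most
$8\kappa(|y|)$. Integrating first in $x$ and using (\ref{far}), we see that
these pairs contribute at most $8\eta^2J(\mu)\le8\eta J(\mu)$.

\smallskip\noindent{\em 3. The remaining pairs in $A$.}\quad
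Here $x\in\Omega$ and $|y|>\max(2|x|,R)$. Then $y_2q\le4\chi(x)y_2/|y|^2$ and
$\kappa(|y|)\ge R^2/(4|y|^3)$. Considering $|y|\le R^{3/2}$ and $|y|>R^{3/2}$
separately gives
\[
\frac{y_2}{|y|^2}\le4R^{-1/2}y_2\,\kappa(|y|)+R^{-3/2}.
\]
These pairs therefore contribute at most
\[
16\eta R^{-1/2}\|\mu\|_1J(\mu)+4R^{-3/2}\|\mu\|_1\int_\Omega\chi\mu .
\]
For large $R$ this is at most $\eta J(\mu)+C\int_\Omega g\mu$.
\epr

\bprof{Proposition \ref{mono}}
On $\Omega$ we have $|\psi[\theta\omega]|\le\eta x_2$ and
$|\dot\theta|\le C\kappa$. The particles which carry $\zeta$ start in
$B_{r_0}$, so for them $\dot\theta\ge c\kappa$ by the second part of
Lemma~\ref{paths}. Since $\zeta\ge0$, the integral in (\ref{derivative}) is at
least $(W-\eta)cJ(\zeta)-CJ(\phi)$. Lemma~\ref{commutators} now gives
\[
\frac d{dt}\mathcal H(\omega)\ge\bigl(cW-(c+9+W)\eta\bigr)J(\zeta)-CJ(\phi)
-C\int_\Omega g\mu .
\]
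The first term on the right is non-negative by (\ref{eta}). Also
$J(\phi)\le2\int_\Omega k(|x|)|\phi|$ by (\ref{weight}). Applying (\ref{once})
to $\phi$ and to $\mu$, we obtain
\begin{equation}\label{almost}
\mathcal H(\omega(T))\ge\mathcal H(\omega(0))-C\bigl(R\delta+R^{-1/2}\bigr).
\end{equation}

It remains to compare $\mathcal H$ with $E-WP$ at the two end points. We have
\[
\mathcal H(f)=\frac12\iint w(x,y)G(x,y)f(x)f(y)\,dx\,dy-W\int\chi x_2f\,dx,
\]
where $w=1-\theta(x)\theta(y)$ satisfies $0\le w\le\chi(x)+\chi(y)$. By
(\ref{kernels}) and (\ref{weight}), $\chi x_2\le R$ and $wG\le2R/|x-y|$. Hence,
at every time,
\begin{equation}\label{remove}
|\mathcal H(\omega)-\mathcal H(\zeta)|
\le R\bigl(2\|I\mu\|_\infty+W\bigr)\|\phi\|_1\le CR\delta .
\end{equation}
At time $0$ the function $\zeta$ vanishes outside $B$, so
$\mathcal H(\zeta(0))=E_0-WP_0$.

At time $T$ put $\xi=\zeta\one_B$. Then
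\[
\mathcal H(\zeta)-(E-WP)(\xi)=\int_\Omega\psi[\xi]\,\zeta
+\frac12\iint_{\Omega\times\Omega}wG\,\zeta(x)\zeta(y)
-W\int_\Omega\chi x_2\zeta .
\]
The middle term is at most
$\int_\Omega\chi\psi[\zeta]\zeta\le\eta\int_\Omega\chi x_2\zeta$. For
$r_1<|x|\le R$ we have $\chi\ge1/4$, and so $\psi[\xi]\le4\eta\chi x_2$. For
$|x|>R$ the first bound in (\ref{kernels}) gives $\psi[\xi]\le C/R$. Since
$5\eta\le W$, it follows that
\[
\mathcal H(\zeta(T))\le(E-WP)(\xi)+C/R .
\]

Combining this with (\ref{almost}) and (\ref{remove}) yields
\[
(E-WP)(\xi)\ge E_0-WP_0-C\bigl(R\delta+R^{-1/2}\bigr).
\]
Take $R=\delta^{-2/3}$, which is large enough if $\delta_0$ is small. The error
is then $C\delta^{1/3}$. In the moving frame a nearest element to $\omega(T)$
vanishes outside $B_{2r}\subset B$ by Lemma~\ref{frame}, and
$\|\omega(T)-\zeta(T)\|_1\le\delta$. This proves the proposition.
\epr

\begin{remark}
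The theorem has two limitations.
\begin{enumerate}
\item
It does not bound $\int x_2|\omega|$, which is part of the norm in several of
the earlier results. The proof is indifferent to how far shed vorticity travels
from the wall.
\item
For flows in the whole plane it covers all mirror symmetric perturbations, but
no others. The symmetry fixes the direction of travel, which is what
Lemma~\ref{paths} needs. Without it a pair with a small net circulation can be
expected to turn and meet its own wake again, and we make no claim about
stability in that case.
\end{enumerate}
\end{remark}

\footnotesize\frenchspacing
\begin{thebibliography}{99}

\bibitem{AC}
K.~Abe and K.~Choi.
Stability of Lamb dipoles.
{\em Arch. Ration. Mech. Anal.}, 244:877--917, 2022.

\bibitem{ACJ}
K.~Abe, K.~Choi and I.-J. Jeong.
Stability of Lamb dipoles for odd-symmetric and non-negative initial
disturbances without the finite mass condition.
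Preprint, 2025.

\bibitem{AJY}
K.~Abe, I.-J. Jeong and Y.~Yao.
Stability for multiple Lamb dipoles.
Preprint, 2025.

\bibitem{Arnold}
V.~I. Arnold.
On an a priori estimate in the theory of hydrodynamical stability.
{\em Amer. Math. Soc. Transl.}, 79:267--269, 1969.

\bibitem{Benjamin}
T.~B. Benjamin.
The alliance of practical and analytical insights into the nonlinear problems
of fluid mechanics.
In {\em Lecture Notes in Math.} 503, pages 8--29. Springer, 1976.

\bibitem{B96}
G.~R. Burton.
Uniqueness for the circular vortex-pair in a uniform flow.
{\em Proc. Roy. Soc. London Ser. A}, 452:2343--2350, 1996.

\bibitem{B05}
G.~R. Burton.
Global nonlinear stability for steady ideal fluid flow in bounded planar
domains.
{\em Arch. Ration. Mech. Anal.}, 176:149--163, 2005.

\bibitem{B21}
G.~R. Burton.
Compactness and stability for planar vortex-pairs with prescribed impulse.
{\em J. Differential Equations}, 270:547--572, 2021.

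\bibitem{BNL}
G.~R. Burton, H.~J. Nussenzveig Lopes and M.~C. Lopes Filho.
Nonlinear stability for steady vortex pairs.
{\em Comm. Math. Phys.}, 324:445--463, 2013.

\bibitem{CJ}
K.~Choi and I.-J. Jeong.
Infinite growth in vorticity gradient of compactly supported planar vorticity
near Lamb dipole.
{\em Nonlinear Anal. Real World Appl.}, 65:103470, 2022.

\bibitem{Douglas}
R.~J. Douglas.
Rearrangements of functions on unbounded domains.
{\em Proc. Roy. Soc. Edinburgh Sect. A}, 124:621--644, 1994.

\bibitem{Lamb}
H.~Lamb.
{\em Hydrodynamics}. Cambridge University Press, sixth edition, 1932.

\bibitem{LSZ}
Z.~Li, P.~Song and T.~Zhou.
On the stability of Lamb--Chaplygin dipole for the 2D Euler equation.
Preprint, 2026.

\bibitem{MP}
C.~Marchioro and M.~Pulvirenti.
{\em Mathematical Theory of Incompressible Nonviscous Fluids}. Springer, 1994.

\bibitem{MM}
Y.~Martel and F.~Merle.
Asymptotic stability of solitons for subcritical generalized KdV equations.
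{\em Arch. Ration. Mech. Anal.}, 157:219--254, 2001.

\bibitem{Montaldi}
J.~Montaldi.
Persistence and stability of relative equilibria.
{\em Nonlinearity}, 10:449--466, 1997.

\bibitem{PRW}
G.~W. Patrick, M.~Roberts and C.~Wulff.
Stability of Poisson equilibria and Hamiltonian relative equilibria by energy
methods.
{\em Arch. Ration. Mech. Anal.}, 174:301--344, 2004.

\bibitem{Kelvin}
W.~Thomson (Lord Kelvin).
Vortex statics.
{\em Phil. Mag.} (5), 10:97--109, 1880.

\bibitem{Yudovich}
V.~I. Yudovich.
Non-stationary flow of an ideal incompressible liquid.
{\em USSR Comput. Math. Math. Phys.}, 3:1407--1456, 1963.

\end{thebibliography}

\end{document}
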